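\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\rw}{\mathsf p}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}
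\title[Lattice actions with one-dimensional center]{Partially hyperbolic lattice actions with one-dimensional center on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth volume preserving actions of lattices in higher rank simple Lie groups that contain a partially hyperbolic diffeomorphism with one-dimensional center. Up to finite index and a double cover, such an action is smoothly conjugate to an affine action on an infranilmanifold, or to a fiberwise affine action on a mapping torus. Nothing is assumed about the topology of the manifold, the geometry of the invariant foliations, integrability of the center, accessibility or ergodicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank at least $2$. By the superrigidity theorems of Margulis and Zimmer, representations of $\Gamma$, and linear cocycles over its measure preserving actions, come from representations of $G$ up to a compact error. The \textbf{Zimmer program} asks whether smooth actions of $\Gamma$ on closed manifolds also have an algebraic origin. The volume preserving examples of Katok and Lewis \cite{KL} show that some hypothesis is needed, and hyperbolicity is the classical candidate. The following question appears in \cite[Conjecture 5]{Gor} and \cite[Question 1.1]{LS}.

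\begin{question}\label{Q}
{\it Suppose that one element of a smooth $\Gamma$-action on a closed manifold $M$ is partially hyperbolic. Must the action be algebraic?}
\end{question}

An answer has to do two things: find a homogeneous structure on $M$, and show that $\Gamma$ acts affinely for it.

For actions with an Anosov element, both steps have a long history, see \cite{KLZ,GS,MQ}. Brown, Rodriguez Hertz and Wang \cite{BRHW} proved global rigidity on nilmanifolds under a lifting hypothesis. Very recently Lee and Maldonado \cite{LM} classified the volume preserving Anosov actions on all closed manifolds.

Less is known when there is a center direction. Lee \cite{Lee} treated volume preserving actions in certain minimal dimensions. Lee and Sandfeldt \cite{LS} proved rigidity for one-dimensional center on tori and on $2$-step nilmanifolds with one-dimensional derived group. They assume that the strong leaves are quasi-isometric and that the action lifts to the universal cover, and on tori they also restrict the linear data. On general manifolds, Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} classified accessible conservative actions of the connected group $G$ for which a dense set of Cartan elements is partially hyperbolic. Rodriguez Hertz and Wang \cite{RHW} showed that real-analytic lattice actions preserving an ergodic volume are homogeneous on an open dense set.

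In this paper we carry out both steps for volume preserving actions with one-dimensional center, on every closed manifold. The main difficulty is the absence of accessibility. A priori the center bundle need not be integrable, and $E^s\oplus E^u$ may be tangent to a complicated lamination, transverse to which the measurable data given by superrigidity are unbounded. We rule this out by constructing a flow along the center that commutes with the whole action.

\begin{notation}\label{N}
Let $\mathbf G$ be a simply connected, almost $\R$-simple algebraic group of real rank at least $2$. Let $G=\mathbf G(\R)$, with Lie algebra $\g$, and let $\Gamma$ be a lattice in $G$.
\end{notation}

Every lattice in a connected simple linear Lie group of rank at least $2$ is a quotient of such a $\Gamma$, so our results cover these lattices too.

\subsection{Main theorems}
Partial hyperbolicity is meant in the pointwise sense, see Section \ref{S:PH}. The mapping torus of a diffeomorphism $A$ of $X$ is $X_A=(X\times\R)/((x,t+1)\sim(Ax,t))$.

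\begin{theorem}\label{T:main}
Let $\Gamma$ be as in Notation \ref{N}, let $M$ be a closed connected manifold and let $\alpha:\Gamma\to\mathrm{Diff}^\infty(M)$ be an action. Assume that
\begin{enumerate}[label=(\roman*)]
\item some $\alpha(\gamma_0)$ is partially hyperbolic with one-dimensional center, and
\item $\alpha$ preserves a probability measure equivalent to Lebesgue measure.
\end{enumerate}
Then, after passing to a finite index subgroup of $\Gamma$ and to a cover of $M$ of degree at most two, $\alpha$ is $C^\infty$ conjugate to one of the following:
\begin{enumerate}[label=(\alph*)]
\item an affine action on an infranilmanifold;
\item an action $\gamma[x,t]=[\rho(\gamma)x,t]$ on $X_A$, where $\rho$ is an affine Anosov action on an infranilmanifold $X$ and $A$ is an affine diffeomorphism commuting with $\rho$.
\end{enumerate}
\end{theorem}

\begin{example}
Case (a) includes the actions of finite index subgroups of $\mathrm{Sp}(2n,\Z)$ on Heisenberg nilmanifolds. It also includes the actions on $\mathbb T^{2n+1}$ of integral orthogonal groups of signature $(n,n+1)$, $n\ge2$, whose center bundle is not $\Gamma$-invariant. For (b), let $\mathrm{SL}(3,\Z)$ act on $(\R^3\otimes\R^2)/(\Z^3\otimes\Z^2)$ and take $A=1\otimes A_0$ with $A_0\in \mathrm{SL}(2,\Z)$ hyperbolic. No finite cover of this mapping torus is a nilmanifold.
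\end{example}

Without assumption (ii) we can identify the only possible obstruction. Fix a finitely supported symmetric probability measure $\rw$ on $\Gamma$ whose support generates $\Gamma$ and contains the identity.

\begin{corollary}\label{C:main}
An action satisfying \textup{(i)} satisfies the conclusion of Theorem \ref{T:main} if and only if
\[\sum_\gamma\rw(\gamma)\int\log\Jac\alpha(\gamma)\,d\mu=0\]
for every $\rw$-stationary probability measure $\mu$ on $M$. This holds in particular if all stationary measures are invariant.
\end{corollary}

\begin{remark}
We do not know whether (ii) is automatic. The theorems of \cite{LS} need no invariant measure and allow semisimple groups, so they are not special cases of Theorem \ref{T:main}.
\end{remark}

\begin{remark}
We borrow several ideas. The algebra of projections in Section \ref{S:rho} is due to Lee and Maldonado \cite{LM}, building on \cite{KLZ,Lee}. Lemma \ref{L:interval} is a version for intervals of a theorem of Witte and Zimmer \cite{WZ}. Commuting center translations, and the use of local rigidity in Section \ref{S:non}, come from \cite{LS}. Lemma \ref{L:subexp} is a partially hyperbolic counterpart of a theorem of Butler \cite{But}. The comparison of charts in Lemma \ref{L:moves} adapts an argument of \cite{RHW} from analytic germs to formal ones.
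\end{remark}

\section{Preliminaries and reductions}

Throughout, $\alpha$ is as in Theorem \ref{T:main}, $m$ is the invariant measure, $f=\alpha(\gamma_0)$ and $d=\dim M$. We write $\gamma x$ for $\alpha(\gamma)x$. Unless we say otherwise, ``invariant'' and ``ergodic'' refer to $\Gamma$.

\subsection{Measurable cocycles}
A cocycle $\beta$ is called bounded if each $\beta(\gamma,\cdot)$ is bounded.

\begin{theorem}[\cite{Zim}, {\cite[Theorem 1.4]{FM03}}]\label{T:super}
A bounded cocycle into a real algebraic group, over an ergodic probability preserving $\Gamma$-space $X$, is cohomologous to $\pi(\gamma)\kappa(\gamma,x)$. Here $\pi$ is a continuous homomorphism defined on $G$, and $\kappa$ is a cocycle into a compact group $K$ centralizing $\pi(G)$. Choosing $K$ minimal makes $X\times_\kappa K$ ergodic.
\end{theorem}

We use two standard consequences of property (T). First, a bounded real cocycle over a probability preserving action is a measurable coboundary. Second, if the action is ergodic and $u(\gamma x)-u(x)$ is bounded for each $\gamma$, then $u$ has exponential tails. Indeed, by the spectral gap, a finite generating set enlarges every set of measure at most $1/2$ by a definite factor.

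\begin{lemma}\label{L:half}
Let $\Gamma$ act on a probability space $(Y,\lambda)$, preserving the measure class, with Jacobian cocycle $J$. Suppose that
\[\frac1n\sum_\gamma\rw^{*n}(\gamma)\int_{Y'}\log J(\gamma,y)\,d\lambda(y)\longrightarrow0\]
for every invariant set $Y'$. Then some probability measure equivalent to $\lambda$ is invariant.
\end{lemma}
\begin{proof}
Let $\lambda(Y')>0$ and let $U$ be the unitary representation on half-densities over $Y'$. By Jensen's inequality
\[\langle U(\rw)^n1,1\rangle=\sum_\gamma\rw^{*n}(\gamma)\int_{Y'}J^{1/2}\,d\lambda\ge e^{-o(n)}.\]
Hence $\|U(\rw)\|=1$, and property (T) gives a nonzero invariant vector. Its square is an invariant density supported in $Y'$. The lemma follows by exhaustion.
\end{proof}

\subsection{Partially hyperbolic diffeomorphisms}\label{S:PH}
Partial hyperbolicity means that there is a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ and a metric such that
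\[\|Dfv^s\|<\|Dfv^c\|<\|Dfv^u\|,\qquad \|Dfv^s\|<1<\|Dfv^u\|\]
for unit vectors $v^\sigma\in E^\sigma(x)$. The three bundles are H\"older. The bundles $E^s,E^u$ are uniquely integrable, to absolutely continuous foliations $W^s,W^u$ with uniformly smooth leaves. A set is \textbf{$su$-saturated} if it is a union of leaves of each of these foliations. The minimal nonempty such sets are the \textbf{accessibility classes}, and $f$ is \textbf{accessible} if there is only one. Since $\dim E^c=1$, either some class is open, or the classes are the $C^1$ leaves of a foliation $\FF$ tangent to $E^s\oplus E^u$ \cite{RRU}.

A \textbf{center arc} is a $C^1$ arc tangent to $E^c$. Such arcs exist through every point, but need not be unique. If $I$ is a short center arc, then $W^\sigma_\loc(I)$ is a $C^1$ disk tangent to $E^c\oplus E^\sigma$ for $\sigma=s,u$ \cite{BBI}. The strong leaves define a \textbf{holonomy} from $I$ to any other center arc crossing this disk. Two nearby center arcs $I,I'$ are related by an unstable holonomy followed by a stable one, through the center arc $W^u_\loc(I)\cap W^s_\loc(I')$.

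\begin{lemma}\label{L:arcs}
\begin{enumerate}[label=(\roman*)]
\item Holonomies between center arcs are $C^1$. A stable holonomy taking $x$ to $y$ has derivative $\lim_{n\to\infty}\|Df^n|_{E^c(x)}\|/\|Df^n|_{E^c(y)}\|$ at $x$. For unstable holonomies let $n\to-\infty$.
\item Let $S$ be a $W^s$-saturated Borel set. Suppose $S\cap W^u_\loc(y)$ has positive leaf volume for all $y$ in a subset of positive length of a center arc. Then $m(S)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J\ni x$ be a tiny subarc with image $J'$, and let $R$ be large. By domination there is a first time $n$ at which $|f^nJ|$ exceeds $R$ times the stable distance between $f^nJ$ and $f^nJ'$. At that time the two lengths have ratio $1+O(1/R)+o(1)$. Before it, both lengths are bounded by a fixed geometric sequence, so the total distortion tends to $0$ as $J$ shrinks. Letting $J$ shrink and then $R\to\infty$ proves (i). By (i) and Fubini's theorem, the set $S$ in (ii) has positive volume in a disk $W^u_\loc(I)$. Now use the absolute continuity of $W^s$.
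\end{proof}

Suppose $f$ lifts to a continuous bundle over $M$ with manifold fibers, with continuous equivariant holonomies along $W^s$ and $W^u$. Suppose also that it is \textbf{distal} on fibers: for some continuous family of fiber metrics, distinct points of a fiber stay a positive distance apart under all iterates. Then a measurable $f$-invariant section is holonomy invariant on a set of full measure. To see this, compare two asymptotic orbits at times when both visit a large Lusin set.

Holonomies exist for affine cocycles whose linear part and its inverse grow uniformly subexponentially, provided the data are \textbf{regular}, meaning continuous and H\"older along $W^s$ and $W^u$. Since $\dim E^c=1$, the map $f$ is center bunched, and the following theorem applies.

\begin{theorem}[{Avila--Santamaria--Viana \cite[Theorems D, E and Section 7]{ASV}}]\label{T:ASV}
Let $s$ be a measurable $f$-invariant section of such a bundle. Let $M_s$ be the set, of full measure, where $s$ has an approximate limit in the sense of Lebesgue density, and redefine $s$ there to be this limit. Then $M_s$ is $su$-saturated and $s$ is holonomy invariant on $M_s$. If $f$ is accessible, then $s$ is continuous on $M$.
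\end{theorem}

We always use this version of $s$. Diffeomorphisms preserve approximate limits. So if $s$ is $\Gamma$-equivariant almost everywhere, then $M_s$ is invariant and $s$ is equivariant at every point of $M_s$.

\subsection{A continuous family of representations}\label{S:rho}
Let $\exp H$ be the hyperbolic part in the Jordan decomposition of $\gamma_0$, and let $\mathfrak a\ni H$ be a maximal split abelian subalgebra of $\g$.

\begin{lemma}\label{L:rho}
There are a representation $\pi$ of $G$ on $V=\R^d$, a splitting $V=V^s\oplus V^c\oplus V^u$ into sums of eigenspaces of $H$, and a H\"older family of representations $\varrho_x:G\to\mathrm{GL}(T_xM)$ isomorphic to $\pi$, such that:
\begin{enumerate}[label=(\roman*)]
\item $D_x\gamma\circ\varrho_x(g)=\varrho_{\gamma x}(\gamma g\gamma^{-1})\circ D_x\gamma$;
\item $H$ is negative on $V^s$ and positive on $V^u$, and every isomorphism from $\pi$ to $\varrho_x$ maps $V^\sigma$ to $E^\sigma(x)$;
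\item on each ergodic component of $m$, Theorem \ref{T:super} holds for the derivative cocycle with frames $C(x):V\to T_xM$ that are such isomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
On an ergodic component write $D_x\gamma=C(\gamma x)\pi(\gamma)\kappa(\gamma,x)C(x)^{-1}$. The Oseledets spaces of $f$ are the images under $C(x)$ of the eigenspaces of $H$. By domination, the projection $e^\sigma(x)$ onto $E^\sigma(x)$ equals $C(x)q^\sigma C(x)^{-1}$ for a spectral projection $q^\sigma$ of $H$. Its push-forward $e^\sigma_\gamma$ under $\gamma$ is H\"older on $M$, and almost everywhere
\[e^\sigma_\gamma(x)=C(x)q^\sigma_\gamma C(x)^{-1},\qquad q_\gamma^\sigma=\pi(\gamma)q^\sigma\pi(\gamma)^{-1}.\]

Up to isomorphism only finitely many $\pi$ occur. Form their direct sum $\Pi$, and let $\mathcal A$ be the algebra generated by the corresponding operators $q^\sigma_\gamma$. It is normalized by $\Pi(G)$, since $\Gamma$ is Zariski dense. It is semisimple, since it is closed under adjoints for an inner product in which $\Pi(G)$ is closed under adjoints and $H$ is symmetric. Its derivations are therefore inner, so $d\Pi=\varrho_1+\varrho_2$ for representations $\varrho_1$ of $\g$ in $\mathcal A$ and $\varrho_2$ in the commutant of $\mathcal A$.

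We claim that $\varrho_2=0$. Otherwise the complexification of some $\pi$ has a summand $V_1\otimes V_2$, irreducible under $\varrho_1\times\varrho_2$, with $V_2$ nontrivial. Let $a$ be the largest eigenvalue of $\ad H$. Since $\g$ is simple, it acts faithfully on $V_2$, so two eigenvalues of $H$ on $V_2$ differ by $a$. The image and kernel of $q^u$ on the summand have the form $V_1^+\otimes V_2$ and $V_1^-\otimes V_2$, and all eigenvalues of $H$ on the first exceed those on the second. So the eigenvalues on $V_1^+$ exceed those on $V_1^-$ by more than $a$, and $V_1^+$ is $\g$-invariant. Then $H$ is positive and has trace zero on $V_1^+\otimes V_2$, so $V_1^+=0$. In the same way $q^s$ vanishes on the summand. It thus lies in the one-dimensional center, a contradiction.

Hence each $d\Pi(X)$ is a noncommutative polynomial in the $q^\sigma_\gamma$, which we choose linearly in $X$. Substituting $e^\sigma_\gamma(x)$ for $q^\sigma_\gamma$ defines $d\varrho_x(X)$. This is H\"older in $x$ and equals $C(x)d\pi(X)C(x)^{-1}$ almost everywhere. By continuity $d\varrho_x$ is a representation for every $x$, and it integrates to $G$. Its isomorphism class is constant because $M$ is connected. Statements (i) and (ii) extend from almost every $x$ by continuity.
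\end{proof}

By (i), the formula
\[B(\gamma,x)=D_x\gamma\circ\varrho_x(\gamma)^{-1}\]
defines a H\"older cocycle that intertwines $\varrho_x$ and $\varrho_{\gamma x}$. In particular it preserves each $E^\sigma$. Almost everywhere $B=C(\gamma x)\kappa(\gamma,x)C(x)^{-1}$. Put
\[c(\gamma,x)=\log\|B(\gamma,x)|_{E^c}\|,\qquad h_0=\operatorname{tr}(H|_{V^u}).\]
The real cocycle $\log|\det B|_{E^u}|$ is a coboundary over every invariant probability measure $\nu$. Therefore
\begin{equation}\label{E:h0}
\text{the Lyapunov exponents of $f$ on $E^u$ have sum $h_0$, $\nu$-almost everywhere.}
\end{equation}

\subsection{Reduction to two cases}
If $V^c$ is $G$-invariant, it is a trivial summand with invariant complement $V^s\oplus V^u$. Then $E^c$ and $E^s\oplus E^u$ are $\Gamma$-invariant, and $e^{c}$ is the derivative along $E^c$. Passing to a double cover or an index two subgroup, we assume in this case that $\Gamma$ preserves an orientation of $E^c$. Whenever we pass to a subgroup, we replace $\gamma_0$ by a power.

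If $V^c$ is not $G$-invariant, then $V$ has no invariant vector and $V^s\oplus V^u$ is not invariant. By Zariski density, finitely many $\Gamma$-translates of $E^s$ and $E^u$ then span $TM$.

\begin{definition}\label{D:acc}
The action is \textbf{non-accessible} if $V^c$ is $G$-invariant and $f$ is not accessible. Otherwise it is \textbf{accessible}.
\end{definition}

We will use the Anosov case in the following form.

\begin{theorem}[{Lee--Maldonado \cite[Theorem 1.1]{LM}}]\label{T:LM}
A $C^\infty$ action of $\Gamma$ on a closed connected manifold that preserves a smooth positive density and contains an Anosov diffeomorphism is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{theorem}

A continuous positive invariant density suffices, because it is smooth by Liv\v sic regularity \cite{LMM}.

\section{Topological rigidity: Center translations}

In this section $V^c$ is $G$-invariant.

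\begin{theorem}\label{T:flow}
The bundle $E^c$ is uniquely integrable. Its integral curves are the orbits of a continuous flow $\eta_t$ that commutes with $\alpha$ and preserves $W^s$ and $W^u$. If $f$ is not accessible, then the accessibility classes are the fibers of a continuous fibration of $M$ over a circle, on which $\Gamma$ acts by rotations.
\end{theorem}

\subsection{An invariant length along the center}
Write $c(\gamma,x)=\varphi(\gamma x)-\varphi(x)$ with $\varphi$ measurable. Subtracting an invariant function, we arrange that
\begin{equation}\label{E:median}
\nu(\varphi\ge0)\ge1/2\quad\text{for almost every ergodic component $\nu$ of $m$.}
\end{equation}
The complement of the set $M_\varphi$ from Theorem \ref{T:ASV} is null and $su$-saturated. By Lemma \ref{L:arcs}(ii) it meets every center arc in a set of zero length. So on every center arc we can define a measure
\[d\ell=e^{-\varphi}\,d(\text{arclength}).\]
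It is equivalent to arclength, but may give infinite mass to every subarc. It is $\Gamma$-invariant, and it is holonomy invariant by Lemma \ref{L:arcs}(i). Comparing by holonomy with finitely many fixed arcs, we see that
\begin{equation}\label{E:short}
\text{for every $\delta>0$ there is $\varepsilon>0$ such that $\ell(I)<\varepsilon$ implies $|I|<\delta$.}
\end{equation}
Let $\OO$ be the set of interior points of center arcs of finite $\ell$-measure. Our aim is to prove that $\OO=M$.

\begin{lemma}\label{L:O}
The set $\OO$ is open, invariant and $su$-saturated, and it contains every open accessibility class. Center curves are unique in $\OO$. An arc of finite $\ell$-measure starting at $x$ can be carried by holonomy to an arc starting at any given point of $W^s(x)$ or $W^u(x)$.
\end{lemma}
\begin{proof}
The first three properties follow from the invariance of $\ell$. An open class lies in $M_\varphi$. It is the union over $n$ of the compact sets reached from a given point by $n$ legs of length at most $n$, and $\varphi$ is bounded on each of these. By Baire's theorem one of them has interior. So the class meets $\OO$, and hence lies in it.

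By \eqref{E:short}, all $f$-iterates of an arc of small $\ell$-measure are short. If two such arcs start at the same point and are related by an unstable holonomy, then corresponding points stay close under forward iteration, so they coincide. The same holds for stable holonomies, and uniqueness follows. For the last claim, cut the arc into pieces of small $\ell$-measure. For each piece in turn, iterate until the two starting points are close, apply a local holonomy and iterate back.
\end{proof}

\subsection{Uniqueness of typical center curves}
If no class is open, we do not yet know that $\OO$ is nonempty. The next lemma provides uniqueness in that case.

\begin{lemma}\label{L:unique}
Suppose that no accessibility class is open. Then $\FF$ is $\Gamma$-invariant. For every invariant probability measure $\nu$, there is exactly one complete center curve through $\nu$-almost every point.
\end{lemma}
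\begin{proof}
The image of a leaf under $\gamma$ is a complete $C^1$ manifold tangent to $E^s\oplus E^u$. It is $su$-saturated because $E^s$ and $E^u$ are uniquely integrable. So it is a leaf.

\emph{Step 1: a majority of expanding maps.} If an orbit $\pi(G)v$ lies in $V^s\cup V^u$, then it lies in one of the two subspaces. Since $H$ has trace zero on its span, $v=0$. By Zariski density and the Noetherian property there are $\gamma_1,\dots,\gamma_k$ with $\bigcap_i\pi(\gamma_i)(V^s\cup V^u)=0$. Let $S$ be the list of the $2k$ elements $\gamma_i\gamma_0^{\pm N}\gamma_i^{-1}$. For large $N$, the length of any nonzero vector in $E^s\oplus E^u$ is at least tripled by one member of each pair, and by both members of some pair. So the distance between two close points of a plaque of $\FF$ is at least doubled by $k+1$ members of $S$.

\emph{Step 2: heights.} Choose measurably a positively oriented unit speed center arc $I_x$ starting at each $x$. A short positively oriented center arc from $x$ ends on the plaque through $I_x(t)$ for a unique small $t$. We call $t$ its height; it is comparable to its length. As $\FF$ is invariant, each $s\in S$ acts on small heights by a map $s(x,t)=(sx,g_{s,x}(t))$, and $s^{-1}$ acts by the inverse map. By Lemma \ref{L:arcs}(i), $g_{s,x}'(t)\to e^{c(s,x)}$ uniformly as $t\to0$. So the Jacobian of $s$ for the measure $\lambda=\nu\times dt/t$ tends uniformly to $1$ as $t\to0$.

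\emph{Step 3: pruning.} Let $T$ be large and $A_0=M\times[e^{-2T},e^{-T}]$. Let $R_j$ be the set of $y\in A_j$ such that $sy\notin A_j$ for at least $k+1$ members of $S$, and let $A_{j+1}=A_j\setminus R_j$. Put
\[\partial_j=\sum_{s\in S}\lambda\{y\in A_j:sy\notin A_j\}.\]
Removing $R_j$ decreases this sum by at least $(k+1)\lambda(R_j)$. The new terms come from pairs with $y\in A_{j+1}$ and $sy\in R_j$. Each point of $R_j$ has at most $k-1$ neighbors in $A_j$, and the Jacobians are close to $1$, so the new terms add at most $k\lambda(R_j)$. Hence $\partial_{j+1}\le\partial_j-\lambda(R_j)$.

Now $\partial_0=O(1)$ and $\lambda(A_0)=T$. So $A_\infty=\bigcap A_j$ has measure at least $T-O(1)$, and its projection to $M$ has $\nu$-measure $1-O(1/T)$. Each $y\in A_\infty$ satisfies $sy\in A_\infty$ for at least $k$ members of $S$.

\emph{Step 4: conclusion.} Let $(x,t)\in A_\infty$. Suppose that two center arcs from $x$ have the same height $t'\le t$ and different endpoints. Since $k+(k+1)>2k$, some $s\in S$ keeps $(x,t)$ in $A_\infty$ and doubles the distance between the endpoints. The image arcs again have height at most $e^{-T}$, so this can be repeated forever, which is absurd. Letting $T\to\infty$, we find that the forward germ of a center curve is unique almost everywhere, for every invariant probability measure.

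Suppose the forward center curves from $x$ branch, for a set of $x$ of positive $\nu$-measure. The first branch point is an equivariant function of $x$. It pushes $\nu$ to a nonzero invariant measure carried by points with non-unique forward germ, a contradiction. The backward direction is the same.
\end{proof}

\subsection{Finiteness of the invariant length}
Put $\OO'=M$ if no accessibility class is open, and $\OO'=\OO$ otherwise. By Lemmas \ref{L:O} and \ref{L:unique}, for every invariant probability measure on $\OO'$, the unit speed center curve $t\mapsto x^t$ through almost every $x$ is unique until it leaves $\OO'$. Let $e(x)\in(0,\infty]$ be its forward exit time. The group acts on pairs $(x,t)$ by
\[\gamma(x,t)=(\gamma x,g_{\gamma,x}(t)),\qquad\text{where }\gamma(x^t)=(\gamma x)^{g_{\gamma,x}(t)},\quad\log g_{\gamma,x}'(t)=c(\gamma,x^t).\]
For an ergodic $\nu$ on $\OO'$, a \textbf{shift} is a finite measurable function $0<\tau\le e$ whose graph is invariant modulo $\nu$.

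\begin{lemma}\label{L:shift}
Either $e$ is a shift, or there are shifts increasing to $\infty$ almost everywhere.
\end{lemma}
\begin{proof}
We first show that every ergodic measure on $\OO'$ has a shift. Consider half-densities on $\{0<t<e(x)\}$ for the class of $\nu\times dt$. The vectors
\[(Tt)^{-1/2}\,\mathbf 1_{[e^{-2T},e^{-T}]}(t)\]
have norm tending to $1$ and are almost invariant as $T\to\infty$. By property (T) there is an absolutely continuous invariant probability measure. The smallest median of its conditional measure over $x$ is a shift.

Shifts are totally ordered, by ergodicity. So some increasing sequence of shifts converges to their essential supremum $\tau$. If $\tau<e$, then $\tau$ is a shift, and $x\mapsto x^{\tau(x)}$ pushes $\nu$ to an ergodic measure on $\OO'$. For a shift $\tau'$ of that measure, $\tau(x)+\tau'(x^{\tau(x)})$ is a larger shift of $\nu$. Hence $\tau=e$.
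\end{proof}

\begin{lemma}\label{L:interval}
Let $\tau$ be a shift and $Y=\{(x,t):0\le t\le\tau(x)\}$. There is an invariant probability measure $\Lambda$ on $Y$ equivalent to $\nu\times dt$. For almost every ergodic component of $\Lambda$, both maps $(x,t)\mapsto x$ and $(x,t)\mapsto x^t$ are injective on a set of full measure.
\end{lemma}
\begin{proof}
Let $\mu$ be a $\rw$-stationary probability measure on $Y$ projecting to $\nu$. Its conditional measures satisfy
\[\mu_x=\sum_\gamma\rw(\gamma)\mu_x^\gamma,\qquad \mu_x^\gamma=(g_{\gamma,x}^{-1})_*\mu_{\gamma x}.\]
So $u(x,t)=\mu_x[0,t]$ is $\rw$-harmonic, and stationarity gives $\sum\rw(\gamma)\int(u\circ\gamma-u)^2d\mu=0$. For $\gamma$ in the support of $\rw$, the distribution functions of $\mu_x$ and $\mu^\gamma_x$ thus agree $\mu_x$-almost everywhere. As $\mu_x^\gamma\ll\mu_x$, the two measures are equal. Hence $\mu$ is invariant, and by symmetry of $\rw$,
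\begin{equation}\label{E:zero}
\sum_\gamma\rw(\gamma)\int c(\gamma,x^t)\,d\mu=0.
\end{equation}

We apply Lemma \ref{L:half} to $\lambda=d\nu(x)\,dt/\tau(x)$, for which $\log J=c(\gamma,x^t)+\log(\tau(x)/\tau(\gamma x))$. The second term is a bounded cocycle and a measurable coboundary, so it contributes $o(n)$. For the first, take the Ces\`aro averages of the measures $\rw^{*j}*(\lambda|_{Y'})$. Their projections are bounded by $\nu$, the fibers of $Y$ are compact, and $c(\gamma,x^t)$ is bounded and continuous in $t$. So along subsequences the averages converge, together with the integrals of $c(\gamma,x^t)$, to stationary measures projecting to multiples of $\nu$. By \eqref{E:zero} the first term contributes $o(n)$ as well. This gives $\Lambda$.

If $\mu$ is ergodic, then $u$ is $\mu$-almost everywhere constant, which forces $\mu_x$ to be a point mass. Almost every component of $\Lambda$ is carried by $\{t<\tau\}$, so the law of $x^t$ is an invariant measure on $\OO'$. The arc is then determined by its length and its endpoint $x^t$. The same argument with the orientation reversed shows that $x^t$ determines $t$.
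\end{proof}

\begin{lemma}\label{L:finite}
For $m$-almost every $x\in\OO'$, every half-open center arc of finite length that starts at $x$ and lies in $\OO'$ has finite $\ell$-measure.
\end{lemma}
\begin{proof}
By symmetry we treat positively oriented arcs. Every invariant probability measure has zero center exponent, because $c$ is a coboundary over it. By \eqref{E:h0}, Pesin's formula and Ruelle's inequality, almost every ergodic component $\nu$ of $m$ has $h_\nu(f)=h_0$. Fix such a $\nu$ on $\OO'$ and a shift $\tau$. The $\ell$-measure of the arc from $x$ to $x^{\tau(x)}$ is almost everywhere a constant $L\in(0,\infty]$. By Lemma \ref{L:shift} it suffices to prove $L<\infty$.

Let $\Lambda=\int\Lambda_\omega\,d\omega$ be the ergodic decomposition. Let $m'$ and $\nu_\omega$ be the images of $\Lambda$ and $\Lambda_\omega$ under $(x,t)\mapsto x^t$. By Lemma \ref{L:interval}, $(M,\nu_\omega)$ and $(M,\nu)$ are isomorphic $\Gamma$-spaces. So $h_{m'}(f)=h_0$, and by \eqref{E:h0} the measure $m'$ satisfies Pesin's formula. Its conditional measures on $W^u$ are therefore absolutely continuous \cite{LY}.

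We claim that $m'\ll m$. Let $m(N)=0$. Let $S$ be the set of points whose forward empirical measures under $f$ converge to a measure that gives $N$ positive mass. Then $S$ is $W^s$-saturated and $m(S)=0$. If $m'(N)>0$, then $m'(S)>0$, so $S\cap W^u_\loc(y)$ has positive leaf volume for a set of $y$ of positive $m'$-measure. But $m'$ is an average of absolutely continuous measures on center arcs. Lemma \ref{L:arcs}(ii) gives $m(S)>0$, a contradiction.

It follows that almost every $\nu_\omega$ is an ergodic component of $m$ satisfying \eqref{E:median}. Choose $R$ with $\nu(\tau\le R)\ge3/4$, and let
\[Y_R=\{(x,t)\in Y:\tau(x)\le R,\ \varphi(x^t)\ge0\}.\]
Then $\Lambda_\omega(Y_R)\ge1/4$ for almost every $\omega$. The measure $d\nu\,d\ell$ on $Y$ is invariant and equivalent to $\Lambda$. It thus equals $\int w(\omega)\Lambda_\omega\,d\omega$ for a function $w$ with $\int w\,d\omega=L$. Consequently
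\[\frac L4\le\int_{Y_R}e^{-\varphi(x^t)}\,dt\,d\nu(x)\le R.\qedhere\]
\end{proof}

\subsection{The center flow and the accessibility classes}
On $\OO$, let $\eta_t$ move each point along its center curve through signed $\ell$-measure $t$. By holonomy invariance, $\ell$ depends continuously on the arc, so this is a continuous local flow. It commutes with $\alpha$, and it preserves $W^s$ and $W^u$ by Lemma \ref{L:O}.

\begin{lemma}\label{L:dich}
We have $\OO=M$. If some accessibility class is open, then $f$ is accessible.
\end{lemma}
\begin{proof}
If no class is open, Lemma \ref{L:finite} shows that $\OO$ contains the whole center curve through almost every point. Since $\OO$ is $su$-saturated, $\OO=M$.

Now let $O$ be an open class. By Lemma \ref{L:O}, the forward and backward lifetimes of $\eta$ are constant on $O$. Since $O$ contains a segment of an orbit, they are infinite. The connected set $\bigcup_t\eta_t(O)$ is a union of open classes, so it equals $O$. Thus no center curve leaves $O$ after finite $\ell$-measure.

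Suppose $z\in\partial O$, and take a center arc through $z$. Comparing with it by holonomy, we see that for every $x\in O$ near $z$, a short center arc from $x$ reaches the class of $z$ and so leaves $O$. For typical $x$ this happens after finite $\ell$-measure, by Lemma \ref{L:finite}. This contradiction shows that $O=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flow}]
The flow is complete by \eqref{E:short}. Assume that $f$ is not accessible. Then the classes form the foliation $\FF$, which is preserved by $\Gamma$ and by the transverse flow $\eta$. On the universal cover there is therefore a continuous function $F$, constant on leaves, with $F\circ\eta_t=F+t$. Since $\widetilde M\cong F^{-1}(0)\times\R$, each level set is a single leaf. Deck transformations and lifts of the maps $\alpha(\gamma)$ change $F$ by constants. So the periods of $F$ define a $\Gamma$-invariant class $b_0\in H^1(M,\R)$, which is nonzero as $M$ is compact. It remains to show that the group of periods is discrete.

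Suppose it is dense. Let $b$ be any $\Gamma$-invariant class, and let $F_b:\widetilde M\to\R$ be a smooth function with periods $b$. For a lift $\tilde\gamma$, the function $F_b\circ\tilde\gamma-F_b$ descends to $M$. Subtracting its $m$-average gives a smooth real cocycle, which is the coboundary of a measurable function $u$. The holonomy invariance in Theorem \ref{T:ASV} says exactly that $F_b-u$ is constant on the lifted strong leaves over $M_u$. Hence $F_b-u=\Theta\circ F$ for a measurable function $\Theta$ defined almost everywhere on $\R$, and
\[\Theta(t+b_0(\sigma))=\Theta(t)+b(\sigma),\qquad\sigma\in\pi_1M.\]
So $\Theta(\cdot+a)-\Theta$ is almost everywhere constant for a dense set of $a$, and then for all $a$, by continuity of translation in measure. Thus $\Theta$ is affine and $b\in\R b_0$. The space of invariant classes is therefore the line $\R b_0$. This space is defined over $\mathbb Q$, so the periods of $b_0$ are discrete after all.
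\end{proof}

\section{Smooth rigidity: Non-accessible actions}\label{S:non}

Let $\alpha$ be non-accessible. By property (T), the rotation action in Theorem \ref{T:flow} has finite image. We pass to its kernel, so that $\Gamma$ preserves every leaf of $\FF$. The leaves are compact, and they are $C^\infty$ by Journ\'e's lemma \cite{Jou}. The map $f$ is Anosov on each of them.

\begin{lemma}\label{L:leaf}
The action on every leaf of $\FF$ is $C^\infty$ conjugate to an affine action on an infranilmanifold, and $\sup_{\gamma,x}|c(\gamma,x)|<\infty$.
\end{lemma}
\begin{proof}
Each of the H\"older cocycles $c$ and $\log\Jac$ has a measurable transfer function. By Theorem \ref{T:ASV}, it is defined and holonomy invariant on a dense set of leaves. Nearby points of a leaf are joined by two short legs, and the leaves have bounded diameter. After subtracting a constant on each of these leaves, the transfer functions are therefore uniformly bounded and equicontinuous. Taking limits, we get continuous, uniformly bounded transfer functions on all leaves, valid for all $\gamma$.

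This bounds $c$. The leafwise Jacobian cocycle is $\log\Jac-c$, so every leaf carries a continuous positive invariant density. Apply Theorem \ref{T:LM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for non-accessible actions]
We follow \cite[Section 4]{LS}. Since $c$ is uniformly bounded, $f$ is normally hyperbolic and center bunched to every order. So the center leaves, and the strong holonomies between them, are uniformly $C^\infty$, and $\FF$ is a $C^\infty$ foliation; see \cite{HPS}, \cite{Jou} and \cite[Lemma 4.1]{GKS}. Thus $M$ fibers smoothly over a circle, with fibers $L_t$.

In a smooth local trivialization, the action on $L_t$ converges in $C^\infty$ to the action on $L_{t_0}$ as $t\to t_0$. The latter is affine. A finite index subgroup lifts to the maximal nilmanifold cover, since the deck group acts faithfully on its first real homology and so misses a congruence subgroup of the group of lifts. By the $C^\infty$ local rigidity of affine actions \cite{FM09}, the two actions of this subgroup are conjugate by diffeomorphisms that tend to the identity in $C^\infty$. The center holonomy $L_{t_0}\to L_t$ is also a conjugacy close to the identity. By expansiveness of $f$, the two conjugacies agree.

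Hence the local projection to $L_{t_0}$ along the center is uniformly $C^\infty$ along $\FF$ and constant along center leaves. By Journ\'e's lemma it is $C^\infty$. The center foliation is thus a smooth $\Gamma$-invariant flat connection on the fibration. It identifies $M$ with the mapping torus of its monodromy $A$, with $\Gamma$ acting on each fiber as on $L_{t_0}$. Since $A$ commutes with an affine Anosov map, it is affine \cite{Wal}. This is case (b).
\end{proof}

\section{Smooth rigidity: Accessible actions}

Now let $\alpha$ be accessible in the sense of Definition \ref{D:acc}. We first show that the superrigidity frames are continuous. We then extend them to formal charts, and show that these charts are permuted by a transitive Lie algebra.

\subsection{Continuity of invariant sections}

\begin{lemma}\label{L:cont}
Let $s$ be a measurable invariant section of a bundle on which $\Gamma$ acts by homeomorphisms covering $\alpha$. Suppose $s=(s_0,s_1)$, where Theorem \ref{T:ASV} applies to $s_0$ and $s_1$ is continuous. Then $s$ is continuous.
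\end{lemma}
\begin{proof}
If $f$ is accessible, this is part of Theorem \ref{T:ASV}. Otherwise finitely many translates of $E^s,E^u$ span $TM$. Near a point $x$, choose a continuous frame of vector fields $X_i$, each tangent to a translate of $W^s$ or $W^u$ and smooth along it. The composition of their flows is continuous and equals $x+\sum t_iX_i(x)+o(|t|)$ in coordinates. By degree theory, every $y$ near $x$ is reached from $x$ by $d$ legs of length $O(\operatorname{dist}(x,y))$.

The set $M_s$ is invariant and $su$-saturated, so it is saturated by all the translates. Hence $M_s=M$. Along a short leg the value of $s$ changes little, by holonomy invariance and equivariance. So $s$ is continuous at $x$.
\end{proof}

Applied to invariant functions, which are constant along legs, the lemma shows that $m$ is ergodic. Applied to real cocycles, it shows that $m$ has a continuous positive density and that $c$ is a continuous coboundary. If $H$ is nonzero on $V^c$, then $f$ is Anosov, and Theorem \ref{T:LM} finishes the proof. So we assume from now on that $V^c=\ker H$. Then
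\begin{equation}\label{E:bdd}
\sup_{n\in\Z}\|Df^n|_{E^c}\|<\infty.
\end{equation}

Choose the group $K$ in Theorem \ref{T:super} minimal, and give $V$ a $K$-invariant norm. Put $D(x)=\max\|C(x)^{\pm1}\|$ and $B^n(x)=B(\gamma_0^n,x)$. Then $\|B^n(x)^{\pm1}\|\le D(x)D(f^nx)$ almost everywhere. The ratio $D(\gamma x)/D(x)$ is bounded for each $\gamma$, so $m(D>R)=O(R^{-a})$ for some $a>0$.

\begin{lemma}\label{L:subexp}
We have $\sup_x\|B^n(x)\|=e^{o(|n|)}$.
\end{lemma}
\begin{proof}
Let $\theta$ be a H\"older exponent of $B$ and let $\varsigma<1$ bound $\|Df^{-1}|_{E^u}\|$. We identify nearby tangent spaces by parallel transport. Fix $\varepsilon>0$ with $e^{4\varepsilon}\varsigma^\theta<1$. Call $y'$ \emph{$R$-good} if $D(f^{-j}y')\le Re^{\varepsilon j}$ for all $j\ge0$. The points that are not $R$-good have measure $O(R^{-a})$. We claim that there is $C_1$ such that, for $R\ge2$ and all $y,y'$ in a set of full measure,
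\begin{equation}\label{E:good}
y'\text{ is $R$-good and }y\in W^u_\loc(y')\quad\Longrightarrow\quad D(y)\le R^{C_1}.
\end{equation}
For $j\ge j_0$ put $Q_j=B^{j_0-j}(f^{-j_0}y)^{-1}B^{j_0-j}(f^{-j_0}y')$. Then $Q_{j+1}=Q_j(1+E_j)$ with $\|E_j\|=O(R^4e^{4\varepsilon j}\varsigma^{\theta j})$. For a suitable $j_0=O(\log R)$ this gives $\|Q_j^{\pm1}\|\le2$. At large times $j$ when both backward orbits visit a Lusin set for $C$, the map $C(f^{-j_0}y)^{-1}Q_jC(f^{-j_0}y')$ is nearly orthogonal. So $D(f^{-j_0}y)\le2Re^{\varepsilon j_0}$. Iterating $j_0$ times gives \eqref{E:good}.

By symmetry it suffices to rule out $\chi:=\lim_{n\to+\infty}\frac1n\log\sup_x\|B^n(x)\|>0$. Let $n$ be large, $R=e^{\chi n/3C_1}$ and $r=e^{-\delta n}$, where $\delta>0$ is so small that $R^{-a}r^{-d}\to0$. By submultiplicativity there is $z$ with $\|B^n(z)\|\ge e^{\chi n}$. Let
\[\Omega=\{y:\operatorname{dist}(f^jy,f^jz)\le r\text{ for }0\le j\le n\}.\]
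For $y\in\Omega$, telescoping gives $\|B^n(y)-B^n(z)\|\le e^{\chi n+o(n)}r^\theta$. Hence
\begin{equation}\label{E:big}
D(y)D(f^ny)\ge e^{\chi n}/2\quad\text{for almost every }y\in\Omega.
\end{equation}

Let $J$ be the unstable Jacobian of $f^n$ at $z$. On $\Omega$ the unstable Jacobian is comparable to $J$. Take a center arc through $z$ and saturate it by stable disks, both of size a small multiple of $r$. By \eqref{E:bdd}, the forward iterates of the resulting disk stay within $r/2$ of the orbit of $z$. For each $w$ in this disk, $\Omega$ contains the $f^n$-preimage of an unstable disk about $f^nw$ of radius comparable to $r$. Absolute continuity gives $m(\Omega)\gtrsim r^d/J$.

Let $\Omega'=\Omega\cap\{D>e^{\chi n/3}\}$. It meets each local unstable leaf in a set of volume $O(1/J)$. So its saturation by local unstable leaves has measure $\gtrsim Jm(\Omega')$. By \eqref{E:good}, after discarding null sets, no point of this saturation is $R$-good. Thus $m(\Omega')/m(\Omega)=O(R^{-a}r^{-d})\to0$. The same argument for $f^{-1}$ and $f^n\Omega$ shows that $D(f^ny)\le e^{\chi n/3}$ for most $y\in\Omega$. This contradicts \eqref{E:big}.
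\end{proof}

\subsection{Equivariant formal charts}
Let $F^k\to M$ be the bundle of $k$-jets at $0$ of charts $(V,0)\to M$. Its structure group $\mathcal D^k$ consists of the $k$-jets of diffeomorphisms of $(V,0)$. The group $\Gamma$ acts on $F^k$ by $\psi\mapsto\gamma\circ\psi\circ\pi(\gamma)^{-1}$, and this action commutes with $K$.

\begin{lemma}\label{L:jets}
There are compatible continuous invariant sections $\sigma^k$ of $F^k/K$ for all $k\ge1$, with $\sigma^1(x)=C(x)K$ almost everywhere.
\end{lemma}
\begin{proof}
Let $Z$ be the centralizer of $\pi(G)$ in $\mathrm{GL}(V)$. The isomorphisms $\pi\to\varrho_x$, taken modulo $K$, form a H\"older bundle with fiber $Z/K$. On it $\Gamma$ acts through $B$, by isometries of the fibers for a $Z$-invariant metric. By Lemma \ref{L:subexp} there are H\"older holonomies. So Lemma \ref{L:cont} shows that $\sigma^1$ is regular.

Suppose $\sigma^{k-1}$ is regular. Its lifts to $F^k/K$ form an affine bundle modelled on $E=S^kT^*M\otimes TM$. Apply Theorem \ref{T:super} to this affine cocycle. An affine action of $G$ and a commuting compact group have a common fixed point, so there is a measurable invariant section. Its difference $u$ from a regular section satisfies $u(fx)=Df\cdot u(x)+w(x)$ with $w$ regular.

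Split $E=E^-\oplus E^0\oplus E^+$ by the signs of the eigenvalues of $d\varrho_x(H)$. Since $\sigma^1$ is continuous, $B$ is uniformly bounded. So $Df$ uniformly contracts $E^-$ and uniformly expands $E^+$. By recurrence, the components $u^\pm$ agree with the regular solutions given by geometric series. On $E^0$ the cocycle is distal and grows at most polynomially, so Theorem \ref{T:ASV} applies to $u^0$. By Lemma \ref{L:cont} the invariant section is continuous, and by holonomy invariance it is regular.
\end{proof}

Let $P^k\subset F^k$ be the compact principal $K$-bundle defined by $\sigma^k$. All the $P^k$ are identified with $P=P^1$, on which $\Gamma$ preserves an ergodic measure of full support. Each $p\in P$ determines a formal chart $\psi_p$, and
\begin{equation}\label{E:chart}
\gamma\circ\psi_p=\psi_{\gamma p}\circ\pi(\gamma).
\end{equation}

\subsection{Vector fields tangent to the bundle of charts}
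A formal vector field $\xi$ at $0\in V$ moves charts infinitesimally by precomposition. This defines a vector $\Xi_\xi(\psi)\in TF^k$, which depends smoothly on the $(k+1)$-jet of $\psi$. The $\Xi_\xi$ are derivations of $\bigcup_kC^\infty(F^k)$, and $[\Xi_\xi,\Xi_\zeta]=\Xi_{[\xi,\zeta]}$ with the appropriate sign convention. Put $\ev(\xi)=\xi(0)$.

Call $\xi$ \textbf{tangent} if $\Xi_\xi(\psi_p)$ lies in the Bouligand tangent cone of the closed set $P^k$, for all $p$ and $k$. Nagumo's theorem \cite[Chapter 4]{AC} then gives, for each $k$, a forward integral curve of $\Xi_\xi$ in $P^k$ from every point. Concatenating such curves shows that sums of tangent fields are tangent. If $\xi$ is tangent and $\xi(0)=0$, then $\Xi_\xi$ generates a one-parameter subgroup of $\mathcal D^k$ that preserves $P^k$, so $\xi\in\kk=\mathrm{Lie}(K)$.

Let $\h$ be the space of $\xi$ for which both $\xi$ and $-\xi$ are tangent. Expanding a commutator of integral curves in $P^{k+2}$ to second order shows that $\h$ is a Lie algebra. The kernel of $\ev|_\h$ is $\kk$, so $\h$ is finite dimensional. It is invariant under $K$, and under $\pi(\Gamma)$ by \eqref{E:chart}. By Zariski density $G$ acts on $\h$ by automorphisms, and $\ev$ is equivariant.

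\begin{lemma}\label{L:moves}
The space $\ev(\h)$ contains $\g\cdot V$.
\end{lemma}
\begin{proof}
Let $V_\chi$ be a weight space of $\mathfrak a$ with $\chi\ne0$. It suffices to show that $\pi(g)^{-1}V_\chi\subset\ev(\h)$ for almost every $g\in G$, since these spaces span $\g\cdot V$.

\emph{Step 1: extending the charts along a weight direction.} Choose $X\in\mathfrak a$ with $\chi(X)=1$. By the ergodic theorem on $G/\Gamma$, for almost every $g$ there are $n_j\to\infty$ with $n_{j+1}/n_j\to1$, and $\delta_j\in\Gamma$, such that $\exp(-n_jX)g\delta_j^{-1}$ stays bounded. The word metric on $\Gamma$ is comparable to the metric of $G$ \cite{LMR}. So $|\delta_j|=O(n_j)$ and $|\delta_{j+1}\delta_j^{-1}|=o(n_j)$. For $v\in\pi(g)^{-1}V_\chi$ we have $|\pi(\delta_j)v|=O(e^{-n_j}|v|)$.

Let $\psi_p^{[N]}$ be the chart with the same $N$-jet as $\psi_p$ that is polynomial of degree $N$ in exponential coordinates. Put
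\[\Psi_{p,j}=\delta_j^{-1}\circ\psi^{[N]}_{\delta_jp}\circ\pi(\delta_j).\]
Write $\epsilon=\delta_{j+1}\delta_j^{-1}$ and $q=\delta_jp$. By \eqref{E:chart}, the maps $\epsilon^{-1}\circ\psi^{[N]}_{\epsilon q}\circ\pi(\epsilon)$ and $\psi_q^{[N]}$ have the same $N$-jet at $0$. Their $C^{N+1}$ norms on a ball of radius $e^{-o(n_j)}$ are $e^{o(n_j)}$. Hence the $k$-jets of $\Psi_{p,j+1}$ and $\Psi_{p,j}$ at $v$ differ by at most
\[\exp\big((C_k-N+o(1))\,n_j\big),\]
where $C_k$ does not depend on $N$. The inverses of the first derivatives also grow at a rate independent of $N$.

So for large $N$ the $k$-jets at $0$ of $\Psi_{p,j}(v+\cdot)$ converge in $F^k$, uniformly in $p$ and locally uniformly in $v$. By the same estimate, the limit $\Psi_p(v)$ does not depend on $N$ or on the choice of the $\delta_j$. It is a formal chart, continuous in $(p,v)$, with $\Psi_p(0)=\psi_p$. Convergence of the $(k+1)$-jets shows that $t\mapsto\Psi_p(tv)$ is $C^1$ in $F^k$. Its derivative at $0$ is $\Xi_v(\psi_p)$, where $v$ is viewed as a constant field.

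\emph{Step 2: the transition map is constant.} Choose $p'\in P$ over the base point of $\Psi_p(v)$, and write $\Psi_p(v)=\psi_{p'}\circ S(p,v)$. This defines $S(p,v)\in K\backslash\mathcal D^k$. For fixed $w\in V_\chi$ put
\[T(g,p)=\pi(g)\,S(p,\pi(g)^{-1}w)\,\pi(g)^{-1}.\]
By \eqref{E:chart}, $T$ is a measurable function on the suspension $(G\times P)/\Gamma$. Since the rank is at least $2$, there is $1\ne s\in\exp\ker\chi$. Replacing $g$ by $sg$ changes neither $v$ nor the admissible sequences $\delta_j$. So $T(sg,p)=\pi(s)T(g,p)\pi(s)^{-1}$.

The $K$-invariant polynomials embed $K\backslash\mathcal D^k$ in a vector space, on which this conjugation is diagonalizable with positive eigenvalues. Recurrent points are therefore fixed, and $T$ is $s$-invariant. By Moore's ergodicity theorem $T$ is almost everywhere constant. Using a countable dense set of $w$ and continuity, we conclude that for almost every $g$, the element $S(p,v)=S(v)$ is independent of $p\in P$, for all $v$ and $k$.

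\emph{Step 3: differentiation.} Fix $k$, and let $S_t\in\mathcal D^k$ be the representative of $S(tv)$ closest to the identity, at distance $\varepsilon_t$. Then $\varepsilon_t\to0$ as $t\to0^+$, and $\Psi_p(tv)\circ S_t^{-1}\in P^k$ for all $p$. Suppose $\varepsilon_t/t\to\infty$ along a sequence. A limit $\zeta$ of $(1-S_t)/\varepsilon_t$ then vanishes at $0$ and is not in $\kk$, while $\Xi_\zeta$ is tangent to $P^k$ everywhere. We saw that this is impossible.

Thus $\varepsilon_t=O(t)$ for every $k$. Representatives whose linear part is $1+O(t)$ are then $1+O(t)$ at every order. By a diagonal argument, $(1-S_t)/t$ converges along a sequence to a formal field $\zeta$ with $\zeta(0)=0$, and $\xi=v+\zeta$ is tangent. In the same way there is a tangent $\xi'$ with $\xi'(0)=-v$. Since $\xi+\xi'\in\kk$, the field $-\xi$ is tangent too. So $\xi\in\h$.
\end{proof}

A \textbf{trajectory} is a concatenation of integral curves in $P^k$ of fields $\Xi_\xi$, with $\xi\in\h$ of norm $1$. We allow infinitely many pieces if the total time is finite.

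Suppose $\ev(\h)=V$, and let $y$ be close to $x$. From any $p$ over $x$, a single piece arrives within $o(\operatorname{dist}(x,y))$ of $y$. Repeating this, we reach the fiber over $y$ in time $O(\operatorname{dist}(x,y))$. The same procedure works for $y\in W^\sigma_\loc(x)$, $\sigma=s,u$, using only fields with $\xi(0)\in V^\sigma$. Indeed, the projected curves are then tangent to $E^\sigma$ and stay in the leaf.

\begin{lemma}\label{L:flat}
If $V^c$ is $G$-invariant, then no subalgebra $\kk\subset\h_1\subset\h$ has $\ev(\h_1)=V^s\oplus V^u$.
\end{lemma}
\begin{proof}
Suppose there is one, and let $\xi_1,\dots,\xi_{d-1}$ be a basis of $\h_1$ modulo $\kk$. Composing their formal flows parametrizes a formal hypersurface through $0$. Let $\Phi$ be a formal defining function for it. By the Poincar\'e--Birkhoff--Witt theorem, every iterated derivative of $\Phi$ along $\h_1$ vanishes at $0$.

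For $p$ over $x$, let $u$ be the function near $x$ that is given in the chart $\psi_p^{[N]}$ by the degree $N$ Taylor polynomial of $\Phi$. All its iterated derivatives of order at most $N$ along the $\Xi_\xi$, $\xi\in\h_1$, vanish at $\psi_p$. By repeated integration, $u=O(L^{N+1})$ at the end of any $\h_1$-trajectory of duration $L$ from $p$. Also $du$ does not vanish on $E^c(x)$. So if a path with four legs in $W^s$ and $W^u$, each of length at most $L$, leads from $x$ to $\eta_t(x)$ with $t$ small, then
\begin{equation}\label{E:flat}
|t|=O(L^N)\quad\text{for every $N$, uniformly in $x$.}
\end{equation}

The foliations $W^s,W^u$ descend to a local product structure on the local orbit space of $\eta$. The displacement $t$ is an additive function of rectangles in that space. The holonomies of the product structure are H\"older, with some exponent $\theta'$. Indeed, two points at distance $L$ in a strong leaf stay close for a number of iterates comparable to $|\log L|$, and so do their images, since $\eta$ commutes with $f$.

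Take a rectangle spanned by two short smooth arcs, and cut both arcs into pieces of length $L$. This gives $O(L^{-2})$ rectangles with sides $O(L^{\theta'})$. By \eqref{E:flat} the total displacement is $O(L^{N\theta'-2})$, so it is zero. Thus $W^s$ and $W^u$ are jointly integrable. This contradicts the accessibility of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for accessible actions]
Let $\mathfrak r$ be the radical of $\h$. We claim that $\g$ acts trivially on $\h/\mathfrak r$. Otherwise $\g$ embeds in $\h/\mathfrak r$ by inner derivations, and the image of $\mathfrak a$ lies in the zero weight space. In that space the image of $\kk$ has codimension at most one, because $\h/\kk$ embeds in $V$. As $\dim\mathfrak a\ge2$, some nonzero element is both split and elliptic, which is impossible in a semisimple Lie algebra.

So $\g\cdot\h\subset\mathfrak r$. Derivations map $\mathfrak r$ into the nilradical, and $\g\cdot\h=\g\cdot(\g\cdot\h)$. Hence the subalgebra $\n$ generated by $\g\cdot\h$ lies in the nilradical. It is invariant under $G$ and $K$, and $\ev(\n)\supset\g\cdot V$ by Lemma \ref{L:moves}. If $V^c$ is not invariant, then $\g\cdot V=V$. If it is, apply Lemma \ref{L:flat} to $\kk+\n$. In both cases $\ev(\n)=V$. An element of $\n\cap\kk$ acts on $\h/\kk=V$ both nilpotently and semisimply, so it is zero. Therefore $\h=\n\rtimes\kk$.

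Next we show that $P$ is smooth. The trajectories joining nearby fibers show that $\sigma^k$ is differentiable. Its derivative in the direction $p(\xi(0))$, for $\xi\in\n$, is the image of $\Xi_\xi(\psi_p)$. So $D\sigma^k$ is a smooth function of $\sigma^{k+1}$. If all the $\sigma^k$ are $C^r$, it follows that they are all $C^{r+1}$. Hence they are $C^\infty$.

The smooth fields $\Xi_\xi$, $\xi\in\n$, now span a flat principal connection on $P$. A horizontal leaf gives a frame of complete vector fields on $\widetilde M$ with the bracket relations of $\n$. This identifies $\widetilde M$ with the simply connected nilpotent group $N$ with Lie algebra $\n$. A deck transformation changes the frame by a constant automorphism in $K$. A lift of $\alpha(\gamma)$ changes it by a constant automorphism in $\pi(\gamma)K$. All these maps are therefore affine. The deck group is discrete and cocompact in $N\rtimes K$, so its linear part is finite \cite{Aus}. Thus $M$ is an infranilmanifold and $\alpha$ is affine. This is case (a).
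\end{proof}

\appendix
\section{Stationary measures and the existence of an invariant volume}

\begin{proof}[Proof of Corollary \ref{C:main}]
The actions in (a) and (b) preserve smooth densities. Pushing such a density down to $M$ and averaging over cosets gives a smooth $\Gamma$-invariant density. Then $\log\Jac$ is a continuous coboundary, and its mean vanishes for every stationary measure.

Conversely, suppose these means vanish. Let $\lambda$ be a smooth probability measure and $Y'$ an invariant Borel set. By the cocycle identity, the expression in Lemma \ref{L:half} is the integral of the continuous function $\sum_\gamma\rw(\gamma)\log\Jac\alpha(\gamma)$ against $\frac1n\sum_{j<n}\rw^{*j}*(\lambda|_{Y'})$. Every limit of these measures is stationary, so the expression tends to $0$. Lemma \ref{L:half} gives assumption (ii), and Theorem \ref{T:main} applies. Finally, the mean vanishes for an invariant measure because $\rw$ is symmetric.
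\end{proof}

\end{document}
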